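# Global solutions and singularity formation for three-dimensional vortex sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study vortex sheets for the three-dimensional incompressible Euler equations without surface tension. The sheets are close to the flat one and are either periodic or decaying at infinity. We prove that a small initial interface of subcritical Sobolev regularity can be prescribed freely outside an arbitrarily thin cone of frequencies, in such a way that the solution is global, becomes analytic and converges to the flat sheet. This is a three-dimensional version of the theorem of Duchon and Robert. Reversing time, we obtain analytic sheets whose curvature blows up in finite time. The singular set can be any nonempty compact set, and the singularity can be of Moore's order $3/2$ at an isolated point. In the periodic case, the data leading to each of these singularities are dense near the flat sheet.

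**Contents.** 1. Introduction. 2. Main results & discussion. 3. The nonlinearity. 4. The linearized problem. 5. The nonlinear problem.

## 1. Introduction

A vortex sheet is a surface across which the tangential velocity of an ideal fluid jumps. It is the basic model of a thin shear layer and of the Kelvin–Helmholtz instability. Our aim is to construct fully three-dimensional sheets that exist for all time, and others that become singular in finite time.

We consider a sheet $x_3=f(t,x)$, with $x\in\mathbb D=\mathbb R^2$ or $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. The flow is irrotational on each side, and the velocity tends to $(\pm1,0,0)$ as $x_3\to\pm\infty$. We write the jump of the velocity potential as $2(x_1+\psi)$. The Euler equations then reduce to the Birkhoff–Rott system (see [18, 9])

$$
\partial_tf=V_3-V_h\cdot\nabla f,\qquad \partial_t\psi=-V_1-V_h\cdot\nabla\psi, \tag{1.1}
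$$

where $V_h=(V_1,V_2)$ and

$$
V(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R^2}\frac{\Omega(x-y)\times\big(y,\,f(x)-f(x-y)\big)}{\big(|y|^2+(f(x)-f(x-y))^2\big)^{3/2}}\,dy, \tag{1.2}
$$

$$
\Omega=\big(-\partial_2\psi,\ 1+\partial_1\psi,\ (1+\partial_1\psi)\partial_2f-\partial_2\psi\,\partial_1f\big).
$$

The linearization at the flat sheet $f=\psi=0$ gives

$$
\partial_t^2f+\partial_1^2f=0, \tag{1.3}
$$

whose Cauchy problem is ill-posed. Sulem, Sulem, Bardos, & Frisch [18] proved that (1.1) is locally solvable for analytic data.

Much more is known for planar flows, which do not depend on $x_2$. Moore [16] predicted that analytic sheets develop singularities of order $3/2$. Duchon & Robert [8] proved that every interface whose slope is small in the Wiener algebra carries a vorticity for which the solution is global, analytic for $t>0$, and asymptotically flat. Their theorem and the work of Caflisch & Orellana [6] yield curvature singularities by time reversal. Beck, Sosoe, & Wong [3] treated two fluids of different densities. We refer to Bardos & Lannes [2] for a survey.

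In three dimensions, Brady & Pullin [5] showed that cylindrical sheets reduce to the planar problem. Ishihara & Kaneda [15] and Hou, Hu, & Zhang [14] gave asymptotic and numerical evidence that Moore's singularity persists without this symmetry. Hou & Hu [13] proved a long but finite lifespan for small analytic data, and Enciso, Fernández, & Meyer [9] recently approximated analytic sheets by smooth Euler flows. We know of no earlier construction of a nonstationary global solution of (1.1), or of a singularity arising from analytic data, that does not reduce to the planar problem.

The obstacle is visible in (1.3). The decaying modes behave like $e^{-t|k_1|}$, whereas the nonlinearity loses a full derivative $|k|$. In the planar case these rates agree and a contraction argument closes. In three dimensions there is no smoothing in the direction $k_1=0$. Albritton & Ogden [1] point out the same obstacle for the complex Euler equations.

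We look for solutions in spaces with weight $e^{\sigma(t)|k|}$. The decaying modes must then be integrated forward in time when $|k_1|>\sigma'|k|$ and backward when $|k_1|<\sigma'|k|$. Between these regions there is a cone of turning points, where ellipticity fails. The main observation is that a *strictly concave* radius $\sigma$ gives a Carleman estimate in this cone. The concavity has to dominate the gradient of the coefficients, and $\sigma''$ has to be integrable. Both requirements can be met because the Wiener norm of that gradient has a small, time-integrable bound.

Several ingredients come from earlier work. The term-by-term summation of the nonlinearity in the Wiener algebra follows Duchon & Robert [8] and, for two-dimensional interfaces, Constantin, Córdoba, Gancedo, Rodríguez-Piazza, & Strain [7]. A time-integrable Wiener norm is used to close $L^2$ estimates by Granero-Belinchón & Magliocca [11], among others. Paralinearization is due to Bony [4]. The commutator proof of Carleman estimates, and their use for solvability by duality, are classical [12].

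### 1.1. Notation & tools

We write $g(x)=\int\hat g(k)e^{ik\cdot x}dk$, where $dk$ is Lebesgue measure on $\mathbb R^2$ or counting measure on $\mathbb Z^2$. On the torus we omit the zero mode of the unknowns. Their means do not enter (1.2) and are recovered by integrating (1.1) in time. The operator $\Lambda$ has symbol $|k|$.

The norm of $L^p(dk)$ is $|\cdot|_p$. The norm and scalar product of $L^2(dt\,dk)$, with $t\in(0,\infty)$, are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. A function of $k$ is called *real* if $U(-k)=\overline{U(k)}$.

We fix exponents

$$
0<s\le r,\qquad \frac1s+\frac1r<2, \tag{1.4}
$$

and define the Sobolev space $\mathcal H^{s,r}$ by

$$
\|g\|_{s,r}=\big||k|\,q\,\hat g\big|_2,\qquad q(k)=|k|^{-1/2}+|k_1|^s+|k_2|^r .
$$

We have $q\ge c(1+|k|)^s$, and $q^{-\gamma}$ is integrable when $\gamma>1/s+1/r$. We can therefore fix $\delta\in(0,1)$ such that

$$
(|k|^\delta+|k|^{-\delta})\,q^{-1}\in L^2(dk). \tag{1.5}
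$$

Elements of $\mathcal H^{s,r}$ belong to $C^{1,\delta}$, and on $\mathbb R^2$ they vanish at infinity. Moreover, $\mathcal H^{r,r}\subset C^N$ for every integer $N<r$.

We also fix $\kappa\in(0,1)$ and set

$$
a=\frac\kappa{16},\qquad \theta=\frac{|k_1|}{|k|},\qquad \Gamma=\{\theta\ge\kappa\},\qquad K=\{a/4\le\theta\le10a\}.
$$

Let $\Pi$ be the Fourier projection onto $\Gamma$. Since $|k|\le C|k_2|$ outside $\Gamma$,

$$
(1-\Pi)\,\mathcal H^{s,r}\subset\mathcal H^{r,r}. \tag{1.6}
$$

The constants $c,C$ and all smallness thresholds depend only on $s,r,\kappa$.

Finally, we recall the Kakutani–Fan–Glicksberg theorem [10]. Let $\mathcal K$ be a nonempty compact convex subset of a locally convex Hausdorff space. Then every set-valued map of $\mathcal K$ into itself with nonempty convex values and closed graph has a fixed point.

## 2. Main results & discussion

### 2.1. Global solutions

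**Definition 2.1.** A solution on an interval $I$ is a real-valued pair $(f,\psi)\in C(I;\mathcal H^{s,r})$ which is $C^1$ in time and satisfies (1.1) at every point.

All our solutions are small in $\mathcal H^{s,r}$. The proof of Lemma 3.1 shows that the principal value (1.2) then exists everywhere.

**Theorem 2.2.** *Let $\mathbb D=\mathbb R^2$ or $\mathbb T^2$, let $\kappa\in(0,1)$, and assume (1.4). There is $\varepsilon_0>0$ such that, for every real-valued $f_0$ with $\|f_0\|_{s,r}\le\varepsilon_0$, system (1.1) has a solution on $[0,\infty)$ with*

$$
\Pi f(0)=\Pi f_0,\qquad \sup_{t\ge0}\big\|e^{at\Lambda}(f,\psi)(t)\big\|_{s,r}\le C\|f_0\|_{s,r}. \tag{2.1}
$$

*Furthermore,*

$$
\sup_{t\ge0}\big\|e^{at\Lambda}\big(f(t)-e^{-t|\partial_1|}\Pi f_0\big)\big\|_{s,r}\le C\|f_0\|_{s,r}^2 . \tag{2.2}
$$

**Remark 2.3.** By (2.1), the sheet is analytic for $t>0$. On the torus it flattens exponentially fast. On the plane, the Cauchy–Schwarz inequality gives $\|\nabla^j(f,\psi)(t)\|_{L^\infty}\le C_jt^{-j-1/2}\|f_0\|_{s,r}$.

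System (1.1) is invariant under $(f,\psi)\mapsto\lambda^{-1}(f,\psi)(\lambda t,\lambda x)$, so $\dot H^2$ is critical. The choice $s=r>1$ gives $\mathcal H^{s,s}=\dot H^{1/2}\cap\dot H^{s+1}$ and covers every subcritical exponent.

### 2.2. Formation of singularities

**Theorem 2.4.** *Assume (1.4). There is $\varepsilon_0>0$ with the following property. Let $T>0$, and suppose that either*

1. *$I=(-\infty,T]$ and $(f^*,\psi^*)=0$, or*
2. *$I=[0,T]$ and $(f^*,\psi^*)$ is a solution on $I$ with $\sup_{t\in I}\|e^{T\Lambda}(f^*,\psi^*)(t)\|_{s,r}\le\varepsilon_0$.*

*Then, for every real-valued $\Phi\in\mathcal H^{s,r}$ and every $\varepsilon>0$, there is a solution $(f,\psi)$ on $I$ such that*

$$
\sup_{t\in I}\big\|e^{a(T-t)\Lambda}(f-f^*,\psi-\psi^*)(t)\big\|_{s,r}\le\varepsilon,\qquad f(T)-\Phi\in\mathcal H^{r,r}.
$$

Thus the sheet is analytic for $t<T$, and at time $T$ it has the singularities of $\Phi$.

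**Corollary 2.5.** *In Theorem 2.4 one can choose $s$, $r$ and $\Phi$ so as to obtain either of the following.*

*(a) Let $\Sigma\subset\mathbb D$ be any nonempty compact set, let $0<\alpha<1$, and let $N\ge2$ be an integer. Then $f(T)\in C^{1,\alpha}(\mathbb D)\cap C^N(\mathbb D\setminus\Sigma)$. For $\alpha'>\alpha$, the function $f(T)$ is not $C^{1,\alpha'}$ near any point of $\Sigma$.*

*(b) Let $\mathbb D=\mathbb T^2$, $\Sigma=\{0\}$ and $c_*\in\mathbb C\setminus\{0\}$. Then*

$$
f(T,x)-\operatorname{Re}\Big[c_*\big(1-e^{ix_1}\cos^2(x_2/2)\big)^{3/2}\Big]\in C^2(\mathbb T^2).
$$

*In both cases, for every ball $B$ centred on $\Sigma$,*

$$
\lim_{t\uparrow T}\|\nabla^2f(t)\|_{L^\infty(B)}=\infty .
$$

### 2.3. Discussion

The slope stays small, so Corollary 2.5 describes a blow-up of the curvature. The profile in (b) is singular only at the origin, where it behaves like $\operatorname{Re}[c_*(x_2^2/4-ix_1)^{3/2}]$. This is a singularity of Moore's order at an isolated point, which no planar or cylindrical sheet can have.

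On the torus, an analytic datum of norm less than $\varepsilon_0$ has a local analytic solution by [18]. This solution satisfies hypothesis 2 of Theorem 2.4 for all small $T$. Hence, for each $\Phi$, the analytic data producing the singularities of $\Phi$ are dense, in the $C^\infty$ topology, among smooth data of norm less than $\varepsilon_0$.

In contrast with [8], Theorem 2.2 does not prescribe the frequencies of $f(0)$ in the thin cone $\theta<\kappa$. By (2.2), that part of $f(0)$ is quadratically small. Some restriction is needed already for (1.3), because the modes with $k_1=0$ neither decay nor become smoother.

We do not claim uniqueness, nor that a datum given in advance develops a singularity. The regularity away from $\Sigma$ in Corollary 2.5 concerns the limiting surface $f(T)$.

## 3. The nonlinearity

### 3.1. The system in Fourier variables

Let

$$
U=|k|\begin{pmatrix}\hat f\\ \hat\psi\end{pmatrix},\qquad A=\begin{pmatrix}0&1\\ \theta^2&0\end{pmatrix}.
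$$

**Lemma 3.1.** *For small $|U|_1$, system (1.1) takes the form*

$$
\partial_tU+|k|AU=|k|\,\mathcal N(U),\qquad \mathcal N(U)(k)=\sum_{n\ge2}\int_{k^1+\dots+k^n=k}M_n(k^1,\dots,k^n)[U(k^1),\dots,U(k^n)]. \tag{3.1}
$$

*The $n$-linear maps $M_n$ are symmetric under simultaneous permutations of frequencies and arguments, and $|M_n|\le C^n$. There are maps $M_n^\infty(\omega,k^2,\dots,k^n)$, bounded and Lipschitz in $\omega\in\mathbb S^1$ with constant $C^n$, such that*

$$
\big|M_n(l,k^2,\dots,k^n)-M_n^\infty(l/|l|,k^2,\dots,k^n)\big|\le C^n\,\frac{|k^2|+\dots+|k^n|}{|l|}. \tag{3.2}
$$

*Reversing the signs of all variables conjugates the coefficients of $M_n$ and of $M_n^\infty$.*

*Proof.* Write $y=\varrho\xi$ with $\varrho\in\mathbb R$ and $\xi\in\mathbb S^1$, and put $D=\int_0^1\xi\cdot\nabla f(x-\tau\varrho\xi)\,d\tau$. Then

$$
V=\frac1{4\pi}\int_{\mathbb S^1}\mathrm{p.v.}\!\int_{\mathbb R}\frac{\Omega(x-\varrho\xi)\times(\xi,D)}{(1+D^2)^{3/2}}\,\frac{d\varrho}\varrho\,d\xi .
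$$

We expand in powers of $D$ and use $\mathrm{p.v.}\int e^{-i\varrho z}\,d\varrho/\varrho=-i\pi\operatorname{sgn}z$. The symmetric truncations of this last integral are uniformly bounded, so dominated convergence justifies the computation for small $|U|_1$.

The constant term vanishes. The linear parts of the first and third components of the numerator are $D-\xi_2\partial_2f$ and $-\xi\cdot\nabla\psi$. Since $\int\xi\operatorname{sgn}(\xi\cdot k)\,d\xi=4k/|k|$, the linear parts of $\hat V_1$ and $\hat V_3$ are $\theta^2|k|\hat f$ and $-|k|\hat\psi$. This gives $A$.

Each coefficient of the term of degree $n$, also after symmetrization, is a real linear combination of symbols

$$
-i\int_{\mathbb S^1}\int_{[0,1]^J}p_0(\xi)\operatorname{sgn}\Big(\xi\cdot\sum_{j=1}^n\tau_jk^j\Big)\prod_{j\in J}\frac{i\,\xi\cdot k^j}{|k^j|}\prod_{j\notin J}\frac{i\,k^j_{\alpha_j}}{|k^j|}\ \prod_{j\in J}d\tau_j\,d\xi .
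$$

The absolute values of the coefficients sum to at most $C^n$. Here $p_0\in\{1,\xi_1,\xi_2\}$, $\alpha_j\in\{1,2\}$, and $J$ indexes the factors $D$. We have $\tau_j=1$ for the factors coming from $\Omega$, and $\tau_j=0$ for the factor $\nabla f$ or $\nabla\psi$ that multiplies $V_h$ in (1.1).

Let $l=k^1$ and $\rho=\sum_{j\ge2}|k^j|$. If $\tau_1$ is fixed at $0$, the symbol already depends on $l$ only through $l/|l|$, and it is Lipschitz in this variable. Otherwise we define the limiting symbol by replacing the sign with $\operatorname{sgn}(\xi\cdot l)$. The result is Lipschitz in $l/|l|$, because

$$
\int|\operatorname{sgn}(\xi\cdot\omega)-\operatorname{sgn}(\xi\cdot\omega')|\,d\xi\le C|\omega-\omega'|.
$$

The two signs can differ only if $\tau_1|\xi\cdot l|\le\rho$. If $\tau_1$ is fixed at $1$, this restricts $\xi$ to a set of measure at most $C\rho/|l|$. If $1\in J$, it restricts $\tau_1$ to a set of measure at most $\rho/|\xi\cdot l|$, and the integrand contains the factor $\xi\cdot l/|l|$. Both cases give (3.2). ∎

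### 3.2. Estimates in the Wiener algebra

Let $\beta(t)=\min(t^{\delta-1},t^{-\delta-1})$, so that $\beta\le1/t$ and $\int_0^\infty\beta=2/\delta$. We define the radius $\sigma$ by

$$
\sigma(0)=0,\qquad \sigma'(t)=a+\frac{a\delta}2\int_t^\infty\beta .
$$

Then $a\le\sigma'\le2a$ and $\sigma''=-a\delta\beta/2$. Our weights are

$$
E=(1+\sigma|k|)^3e^{\sigma|k|},\qquad E_1=(1+\sigma|k|)e^{\sigma|k|},\qquad w=|k|^{1/2}qE,
$$

$$
\nu=\frac{|k|}{1+t|k|},\qquad \eta=\min\Big(1,\frac\beta{|k|}\Big).
$$

Both $E$ and $E_1$ are submultiplicative in $k$, and $|k|\eta\le2\nu$. The function

$$
p=\partial_t\log E=\sigma'|k|\Big(1+\frac3{1+\sigma|k|}\Big)
$$

satisfies

$$
a|k|\le p\le8a|k|,\qquad|\nabla_kp|\le C,\qquad-\partial_tp\ge c\,(\beta|k|+\nu^2). \tag{3.3}
$$

In particular, $e^{at|k|}\le E\le e^{\kappa t|k|/2}$.

We measure solutions and sources in the norms

$$
\|U\|_X=\|wU\|+\sup_t|qEU|_2+\operatorname*{ess\,sup}_t\big||k|^{-1}qE\,\partial_tU\big|_2,
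$$

$$
\|F\|_Y=\big\||k|^{-1}F\big\|+\|t\,1_KF\|+\operatorname*{ess\,sup}_t\big||k|^{-3/2}F\big|_2 .
$$

**Lemma 3.2.** *For almost every $t$,*

$$
|EU|_1\le C\|U\|_X,\qquad\big||k|E_1U\big|_1+|E_1\partial_tU|_1\le C\beta(t)\|U\|_X .
$$

*Proof.* We write $|k|=t^{\delta-1}|k|^\delta(t|k|)^{1-\delta}$ for $t\le1$, and $|k|=t^{-\delta-1}|k|^{-\delta}(t|k|)^{1+\delta}$ for $t\ge1$. This gives $|k|E_1\le C\beta\,(|k|^\delta+|k|^{-\delta})E$. The claims follow from (1.5) and the Cauchy–Schwarz inequality. ∎

Let $\mathcal S$ be the space of scalar or matrix symbols $b(t,m,\omega)$, where $m$ is a frequency (zero included) and $\omega\in\mathbb S^1$, with norm

$$
\|b\|_{\mathcal S}=\operatorname*{ess\,sup}_t\int\Big[\Big(1+\frac{|m|}\beta\Big)\|b(t,m,\cdot)\|_{\rm Lip}+\frac1\beta\sup_\omega|\partial_tb(t,m,\omega)|\Big]dm .
$$

The Lipschitz norm includes the supremum, and $\partial_t$ is the weak derivative. With convolution in $m$ as product, written simply $bc$, the space $\mathcal S$ is a Banach algebra. Lipschitz functions of $\omega$ act on it boundedly. We define

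$$
T_bh(k)=\int_{|k-l|\le|l|/2}b(t,k-l,l/|l|)\,h(l)\,dl,\qquad b^*(t,m,\omega)=\overline{b(t,-m,\omega)}^{\,T}.
$$

We call $b$ *real* if $b(t,-m,-\omega)=\overline{b(t,m,\omega)}$. In that case $T_b$ commutes with $h\mapsto\overline{h(-\,\cdot)}$.

Let $\gamma$ be a constant multiple of a product of powers of $|k|,\nu,\eta,\beta,t$. We say that an operator is $O(\gamma)$ if its kernel vanishes unless $C^{-1}\le|k|/|l|\le C$ and is bounded by $\gamma(t,l)\,G_t(k-l)$, with $\sup_t|G_t|_1\le C$. By Young's inequality, such an operator $\mathcal O$ satisfies

$$
\|\mathcal Oh\|\le C\|\gamma h\|,\qquad|\langle\mathcal Oh,h\rangle|\le C\|\gamma^{1/2}h\|^2 .
$$

The class is stable under adjoints, and the weights multiply under composition. Functions of $(t,k)$ are regarded as multiplication operators.

**Lemma 3.3.** *Let $\|b\|_{\mathcal S},\|c\|_{\mathcal S}\le1$, and let $\varphi(t,k)$ be a scalar function with $|\nabla_k\varphi|\le C|k|^{j-1}$. Then*

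$$
T_b=O(1),\qquad\partial_tT_b=O(\beta),\qquad[\varphi,T_b]=O(|k|^j\eta),
$$

$$
T_bT_c-T_{bc}=O(\eta),\qquad T_b^*-T_{b^*}=O(\eta).
$$

*Proof.* The first two claims are immediate. For the others we use $\min(1,x/|l|)\le\eta(t,l)(1+x/\beta)$.

The kernel of the commutator at $(l+m,l)$ is bounded by $C|l|^j\min(1,|m|/|l|)\sup_\omega|b(m)|$.

For the product, let $m'$ and $m''$ be the frequencies of $b$ and $c$. If $|m'|+|m''|\le|l|/4$, all the cutoffs equal one, and the directions of $l+m''$ and $l$ differ by at most $2|m''|/|l|$. In every case, the integrand of the difference is therefore at most

$$
C\min\Big(1,\frac{|m'|+|m''|}{|l|}\Big)\|b(m')\|_{\rm Lip}\|c(m'')\|_{\rm Lip}.
$$

The kernel of $T_b^*$ is $b^*(k-l,k/|k|)\,1_{|k-l|\le|k|/2}$, and the same comparison applies. ∎

### 3.3. Estimates for the remainder

For small $U\in X$ we define the matrix symbol

$$
b_U(t,m,\omega)=e^{\sigma m\cdot\omega}\sum_{n\ge2}n\int_{k^2+\dots+k^n=m}M_n^\infty(\omega,k^2,\dots,k^n)[\,\cdot\,,U(k^2),\dots,U(k^n)]
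$$

and the remainder

$$
R_U=|k|w\,\mathcal N(U)-T_{b_U}|k|wU .
$$

Both are real when $U$ is real. With the notation

$$
P_b=\partial_t+|k|A-p-T_b|k|,
$$

equation (3.1) becomes

$$
P_{b_U}(wU)=R_U. \tag{3.4}
$$

**Proposition 3.4.** *If $\|U\|_X,\|U'\|_X\le\epsilon$ and $\epsilon$ is small, then*

$$
\|b_U-b_{U'}\|_{\mathcal S}\le C\|U-U'\|_X,\qquad\|R_U-R_{U'}\|_Y\le C\epsilon\|U-U'\|_X .
$$

*Proof.* Both $b_U$ and $R_U$ are series of multilinear integrals, starting at degrees one and two respectively. It suffices to bound the terms coming from $M_n$ by $C^n$ when their arguments are arbitrary elements $U^1,\dots,U^n$ of the unit ball of $X$.

*Step 1: the symbol.* The Lipschitz norm of $\omega\mapsto e^{\sigma m\cdot\omega}$ is at most $E_1(m)\le\prod_{j\ge2}E_1(k^j)$. Its time derivative is at most $C|m|E_1(m)$. Since $|m|\le\sum_{j\ge2}|k^j|$, Lemma 3.2 gives the bound in $\mathcal S$.

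*Step 2: the first and third parts of the $Y$ norm.* The term $T_{b_U}|k|wU$ is controlled by Step 1 and Lemma 3.3. For the $n$-linear part $\mathcal N_n$ of $\mathcal N$, we need $|qE\mathcal N_n|_2\le C^n$ and $\|w\mathcal N_n\|\le C^n$.

For $|k|\ge1$ we have $q(k)\le C^n\sum_jq(k^j)$, and Young's inequality applies. For $|k|\le1$ we use that $q$ is locally square integrable, together with

$$
|E\mathcal N_n|_\infty\le C^n|EU^1|_2|EU^2|_2\prod_{j\ge3}|EU^j|_1 .
$$

This proves the first bound, using only the norms $|qEU^j|_2$ at the given time.

For the second bound we use

$$
|k|^{1/2}q(k)=1+|k|^{1/2}(|k_1|^s+|k_2|^r)\le C^n\sum_{i,j}|k^i|^{1/2}q(k^j).
$$

We put the $j$-th factor in $L^2(dk)$ and the others in $L^1(dk)$. Since $\big||k|^{1/2}EU^i\big|_1\le C|wU^i|_2$, we obtain $|w\mathcal N_n|_2\le C^n\sum_i|wU^i|_2$, as required.

*Step 3: the cone $K$.* Choose $c_0\le1/4$ so that, if $k\in K$ and $|k-l|\le c_0|l|$, the segment $[l,k]$ lies in $\{a/8\le\theta\le11a\}$. Put

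$$
\rho_i=\sum_{j\ne i}|k^j|,\qquad D_i=\{\rho_i\le c_0|k^i|\}.
$$

The sets $D_1,\dots,D_n$ are disjoint. Let $D_0$ be the complement of their union. Write $l=k^1$, $m=k-l$ and $\omega=l/|l|$. By the symmetry of $M_n$, the term of degree $n$ in $R_U$ is represented by the kernel

$$
r_n=(n1_{D_1}+1_{D_0})\,|k|w(k)M_n-n\,1_{|m|\le|l|/2}\,|l|w(l)\,e^{\sigma m\cdot\omega}M_n^\infty .
$$

We claim that

$$
|r_n|\le C^n\sum_iw(k^i)\,\rho_i\prod_{j\ne i}E_1(k^j)\qquad\text{for }k\in K. \tag{3.5}
$$

On $D_1$, the logarithmic gradient of $|k|^{3/2}q\,(1+\sigma|k|)^3$ is at most $C/|l|$ along $[l,k]$. Moreover, $0\le|k|-|l|-m\cdot\omega\le|m|^2/|l|$. Hence

$$
\big||k|w(k)-|l|w(l)e^{\sigma m\cdot\omega}\big|\le Cw(l)\,|m|E_1(m).
$$

Together with (3.2), this gives (3.5) on $D_1$.

Outside $D_1$ we have $|l|\le C\rho_1$, so the second term of $r_n$ satisfies (3.5) by itself.

It remains to bound the first term on $D_0$. Choose $i$ such that $|k_2^i|$ is largest. Since $k\in K$, we have $|k|\le C|k_2|\le Cn|k^i_2|$. Using $s\le r$, we find

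$$
|k|^{1/2}q(k)\le C^n\big(1+|k_2^i|^{r+1/2}\big)\le C^n|k^i|^{1/2}q(k^i).
$$

Therefore $w(k)\le C^nw(k^i)e^{\sigma\rho_i}$. On $D_0$ we also have $|k|\le|k^i|+\rho_i\le C\rho_i$. This proves (3.5).

By Young's inequality and Lemma 3.2, the $L^2(K)$ norm of the corresponding integral is at most $C^n\beta(t)\sum_i|wU^i|_2$. Since $t\beta\le1$, this bounds the second part of the $Y$ norm. ∎

## 4. The linearized problem

In this section, a *test function* is a Lipschitz map $(0,\infty)\to L^2(dk)$ supported in a compact subset of $\{t>0,\ k\ne0\}$.

### 4.1. Carleman estimates

**Lemma 4.1.** *Let $\lambda\in\mathcal S$ be a scalar symbol with $\|\lambda\|_{\mathcal S}\le\epsilon$, and let*

$$
Q=-\partial_t+|k_1|-p+T_\lambda|k| .
$$

*If $\epsilon$ is small, then $\|\nu g\|\le C\|Qg\|$ for every scalar test function $g$.*

*Proof.* Write $Q=-\partial_t+H$, where $H=\mu+G$, $\mu=|k_1|-p$ and $G=T_\lambda|k|$. Integration by parts gives

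$$
\|Qg\|^2-\|Q^*g\|^2=\big\langle\big(\partial_t(H+H^*)+[H^*,H]\big)g,\,g\big\rangle .
$$

By Lemma 3.3, $\partial_t(H+H^*)=-2\partial_tp+O(\epsilon\beta|k|)$.

Since $|\nabla_k\mu|\le C$, the commutator $[\mu,G]$ and its adjoint are $O(\epsilon|k|^2\eta)$. Scalar symbols commute, so $G^*G$ and $GG^*$ both equal $T_{\lambda^*\lambda}|k|^2+O(\epsilon|k|^2\eta)$. As $|k|^2\eta\le\beta|k|$, it follows that $[H^*,H]=O(\epsilon\beta|k|)$.

By (3.3),

$$
\|Qg\|^2\ge\iint\big(2c\,\nu^2+(2c-C\epsilon)\beta|k|\big)|g|^2\,dk\,dt,
$$

and the claim follows. ∎

**Proposition 4.2.** *If $\|b\|_{\mathcal S}\le\epsilon$ and $\epsilon$ is small, then every test function $h=(h_1,h_2)^T$ satisfies*

$$
\|\nu h\|+\big\|1_{K^c}|k|h\big\|\le C\|P_b^*h\|. \tag{4.1}
$$

*Sketch of the proof.* Outside $K$, the operator $P_0^*$ gains a full derivative, and the term containing $b$ is a perturbation. Inside $K$, only the component $h_1+\theta h_2$ has a turning point. We correct this component so that it solves a scalar equation up to small errors, and then apply Lemma 4.1.

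*Proof of Proposition 4.2.* We have $P_b^*=-\partial_t+|k|A^T-p-|k|T_b^*$. Let $\chi=\chi(\theta)$ be a Lipschitz cutoff supported in $K$ and equal to one for $a/2\le\theta\le9a$. By Lemma 3.3,

$$
P_b^*-P_0^*=O(\epsilon|k|),\qquad[P_b^*,\chi]=O(\epsilon\nu). \tag{4.2}
$$

*Step 1: elliptic estimates.* Let $F=P_0^*h$ and $h_+=h_1+\theta h_2$. Then

$$
(-\partial_t+|k_1|-p)h_+=F_1+\theta F_2,\qquad(-\partial_t-|k_1|-p)h_2=F_2-|k|h_+ . \tag{4.3}
$$

Let $\gamma=|k|$ or $\gamma=\nu$. We multiply the second equation by $-\gamma^2|k|^{-1}\overline{h_2}$ and integrate. Since $\partial_t\gamma\le0$ and $p\ge a|k|$, we get

$$
\|\gamma h\|\le C\big\|\gamma|k|^{-1}P_0^*h\big\|+C\|\gamma h_+\|. \tag{4.4}
$$

Taking $\gamma=\nu$ and using (4.2), we obtain

$$
\|\nu h\|\le C\|P_b^*h\|+C\|\nu h_+\|. \tag{4.5}
$$

Suppose next that $h$ is supported in $\{\theta\le a/2\}\cup\{\theta\ge9a\}$. On this set, $|k_1|-p$ has modulus at least $a|k|/2$ and a sign independent of $t$. Multiplying the first equation of (4.3) by $\pm|k|\overline{h_+}$ gives $\||k|h_+\|\le C\|P_0^*h\|$. By (4.4) with $\gamma=|k|$, and by (4.2), it follows that $\||k|h\|\le C\|P_b^*h\|$.

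For general $h$, we apply this estimate to $(1-\chi)h$ and find

$$
\big\||k|(1-\chi)h\big\|\le C\|P_b^*h\|+C\epsilon\|\nu h\|. \tag{4.6}
$$

*Step 2: the turning points.* Let $d=-b^*$, so that

$$
P_b^*=-\partial_t-p+(A^T+T_d)|k|+O(\epsilon\nu).
$$

By the contraction principle in $\mathcal S$, the system

$$
\lambda-z=d_{11}+(\theta+z)d_{21},\qquad\lambda+z=\frac{d_{12}+(\theta+z)d_{22}-\lambda z}{\max(\theta,a/4)}
$$

has a solution $(z,\lambda)$ of norm at most $C\epsilon$. For directions in $K$, these equations say that

$$
(1,\ \theta+z)(A^T+d)=(\theta+\lambda)(1,\ \theta+z). \tag{4.7}
$$

Let $\zeta=t\nu\le1$, and define $Lh=h_++T_z\zeta h_2$. With $Q$ as in Lemma 4.1, we claim that

$$
(QL-LP_b^*)\chi=O(\epsilon\nu). \tag{4.8}
$$

Indeed,

$$
QL-LP_b^*=-(\partial_tL)-[p,L]+(\theta+T_\lambda)|k|L-L(A^T+T_d)|k|+O(\epsilon\nu).
$$

The first term is $O(\epsilon\nu)$, because $\beta\zeta\le\nu$ and $0\le\partial_t\zeta\le\nu$. The second is $O(\epsilon|k|\eta)$, and hence $O(\epsilon\nu)$.

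In the next two terms we may replace $\zeta$ by $1$, since $|k|(1-\zeta)=\nu$. The contributions containing none of $z,\lambda,d$ cancel exactly. By Lemma 3.3, the rest equals $T_e|k|+O(\epsilon\nu)$, where $e$ is the right side of (4.7) minus its left side. The symbol $e$ vanishes for directions in $K$, so $T_e|k|\chi=0$. This proves (4.8).

We now apply Lemma 4.1 to $L\chi h$. By (4.8) and (4.2),

$$
\|\nu\chi h_+\|\le\|\nu L\chi h\|+C\epsilon\|\nu h\|\le C\|P_b^*h\|+C\epsilon\|\nu h\| .
$$

Combining this with (4.5) and (4.6), and absorbing $C\epsilon\|\nu h\|$, we obtain (4.1). ∎

### 4.2. Solvability

For $W\in X$, and for $g\in L^2(dk)$ supported in $\Gamma$, we set

$$
\operatorname{tr}W=1_\Gamma\,q\,W_1(0),\qquad Sg=q^{-1}e^{-t|k_1|}g\begin{pmatrix}1\\ \theta\end{pmatrix}.
$$

Then $P_0(wSg)=0$ and $\operatorname{tr}Sg=g$. On $\Gamma$ we have $Ee^{-t|k_1|}\le e^{-\kappa t|k|/2}$, so that

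$$
\|Sg\|_X+\big\|t|k|wSg\big\|\le C|g|_2 . \tag{4.9}
$$

Lemma 3.3 also gives

$$
\big\|T_b|k|wU\big\|_Y\le C\|b\|_{\mathcal S}\big(\|U\|_X+\|t|k|wU\|\big). \tag{4.10}
$$

**Proposition 4.3.** *Let $b$ be real, with $\|b\|_{\mathcal S}\le\epsilon$ small. Let $F\in Y$ and $g\in L^2(dk)$ be real, with $g$ supported in $\Gamma$. Then there is a real $W\in X$ such that*

$$
P_b(wW)=F,\qquad\operatorname{tr}W=g,\qquad\|W-Sg\|_X\le C\big(\|F\|_Y+\epsilon|g|_2\big).
$$

*Moreover, every $W\in X$ with $P_b(wW)\in Y$ satisfies $qEW\in C([0,\infty);L^2(dk))$.*

*Proof.* Since $\nu^{-1}=|k|^{-1}+t$, estimate (4.1) yields $|\langle F,h\rangle|\le C\|F\|_Y\|P_b^*h\|$ for all test functions $h$. By the Riesz representation theorem, there is a unique $v$ in the closure of the range of $P_b^*$ such that $P_bv=F$ weakly. It depends linearly on $F$, and $\|v\|\le C\|F\|_Y$.

For any $v\in L^2(dt\,dk)$ solving $P_bv=F$, the equation bounds $\||k|^{-1}\partial_tv\|$ by $C(\|v\|+\|F\|_Y)$. The one-dimensional Sobolev inequality gives

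$$
\int|k|^{-1}\sup_t|v|^2\,dk\le2\|v\|\,\big\||k|^{-1}\partial_tv\big\| .
$$

Hence $|k|^{-1/2}v$ is bounded and continuous with values in $L^2(dk)$, which proves the last assertion. The remaining part of the $X$ norm of $v/w$ is controlled by the identity

$$
w\,\partial_t(v/w)=F-|k|Av+T_b|k|v.
$$

Thus $\mathcal RF=v/w$ defines a bounded linear operator $\mathcal R:Y\to X$ with $P_b(w\mathcal RF)=F$.

For $g'$ supported in $\Gamma$, put

$$
W=Sg'+\mathcal R\big(F+T_b|k|wSg'\big).
$$

Then $P_b(wW)=F$. By (4.9) and (4.10), we have $\operatorname{tr}W=g'+\mathcal Eg'+\operatorname{tr}\mathcal RF$, where $\mathcal E$ has norm at most $C\epsilon$ on $L^2(\Gamma)$. A Neumann series gives $g'$ such that

$$
\operatorname{tr}W=g,\qquad|g'-g|_2\le C(\|F\|_Y+\epsilon|g|_2).
$$

The estimate for $W-Sg$ follows. Finally, we replace $W$ by $\frac12\big(W+\overline{W(t,-\,\cdot)}\big)$ to make it real. ∎

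## 5. The nonlinear problem

### 5.1. Construction of solutions

**Proposition 5.1.** *Let $0<T\le\infty$, and let $U^*\in X$ be real and solve (3.1) on $(0,T)$. Let $g\in L^2(dk)$ be real and supported in $\Gamma$. Assume that*

$$
\epsilon=\|U^*\|_X+\big\|t|k|wU^*\big\|+|g|_2
$$

*is small. Then there is a real $W\in X$, with $qEW\in C([0,\infty);L^2(dk))$, such that $U^*+W$ solves (3.1) on $(0,T)$ and*

$$
\operatorname{tr}W=g,\qquad\|W-Sg\|_X\le C\epsilon|g|_2 .
$$

*Proof.* Let $W$ be real with $\|W-Sg\|_X\le|g|_2$, and put $U=U^*+W$. Consider the linear problem

$$
P_{b_U}(w\widetilde W)=1_{t<T}\big(R_U-R_{U^*}+T_{b_U-b_{U^*}}|k|wU^*\big),\qquad\operatorname{tr}\widetilde W=g. \tag{5.1}
$$

By Proposition 3.4, (4.9) and (4.10), we have $\|b_U\|_{\mathcal S}\le C\epsilon$, and the source has $Y$ norm at most $C\epsilon|g|_2$. Proposition 4.3 therefore gives a real solution with $\|\widetilde W-Sg\|_X\le C_0\epsilon|g|_2$.

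Assume that $C_0\epsilon\le1$, and let

$$
\mathcal K=\{W\text{ real}:\ \|W-Sg\|_X\le C_0\epsilon|g|_2\}.
$$

This set is convex, closed and bounded in the separable Hilbert space $L^2(w^2dt\,dk)$. It is therefore compact and metrizable in the weak topology. To each $W\in\mathcal K$ we assign the set of solutions $\widetilde W\in\mathcal K$ of (5.1). This set is nonempty and convex.

We check that the graph is closed. Let $W^j\rightharpoonup W$ and $\widetilde W^j\rightharpoonup\widetilde W$, where each pair satisfies (5.1). On bounded sets of frequencies, $qW^j$ and $q\widetilde W^j$ are uniformly Lipschitz in time with values in $L^2(dk)$. Consequently, $qEW^j(t)$ and $qE\widetilde W^j(t)$ converge weakly in $L^2(dk)$ for every $t\ge0$. In particular, the trace condition passes to the limit.

Now pair (5.1) with a test function $h$. At a fixed time, each nonlinear term of degree $n$ has the form

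$$
\int\Psi(k^1,\dots,k^n)\big[(qEZ^1)(k^1),\dots,(qEZ^n)(k^n)\big]\,dk^1\cdots dk^n .
$$

Each $Z^i$ is one of $U^*,W^j,\widetilde W^j$. The kernel $\Psi$ is independent of $j$ and satisfies

$$
|\Psi|\le C_hC^n\,|h(t,k^1+\dots+k^n)|\prod_iq(k^i)^{-1}.
$$

Since $q^{-1}\in L^2\cap L^\infty$, this kernel is square integrable. Tensor products of weakly convergent sequences in $L^2$ converge weakly, so each term passes to the limit. The terms are bounded by $C_h(C\epsilon)^n$, and dominated convergence in $n$ and $t$ shows that $(W,\widetilde W)$ satisfies (5.1).

The Kakutani–Fan–Glicksberg theorem now gives a fixed point $\widetilde W=W$. On $(0,T)$ we add (5.1) to the equation $P_{b_{U^*}}(wU^*)=R_{U^*}$ and obtain (3.4). Continuity in time follows from Proposition 4.3. ∎

### 5.2. Proof of Theorem 2.2

We apply Proposition 5.1 with $T=\infty$, $U^*=0$ and $g=1_\Gamma|k|q\hat f_0$, and we define $(f,\psi)$ by $W=|k|(\hat f,\hat\psi)^T$.

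The function $W$ is continuous in time with values in $L^1(dk)$. By Lemma 3.1, the right sides of (1.1) are therefore continuous, and $(f,\psi)$ is a solution in the sense of Definition 2.1.

The condition $\operatorname{tr}W=g$ means that $\Pi f(0)=\Pi f_0$. Since $E\ge e^{at|k|}$, the bounds (4.9) and $\|W-Sg\|_X\le C|g|_2^2$ give (2.1) and (2.2). ∎

### 5.3. Proof of Theorem 2.4

System (1.1) is invariant under

$$
(f,\psi)(t,x)\mapsto(f,-\psi)(T-t,-x_1,x_2).
$$

Indeed, this map changes $\Omega$ into $(-\Omega_1,\Omega_2,\Omega_3)$ and $V$ into $(V_1,-V_2,-V_3)$. We apply it to $(f^*,\psi^*)$ and reflect $\Phi$ accordingly. The singular time becomes $0$, and $I$ becomes $[0,\infty)$ or $[0,T]$.

In case 1 we take $U^*=0$. In case 2 we take $U^*=|k|(\hat f^*,\hat\psi^*)^T$ on $[0,T]$, extended by $U^*(t)=e^{-(t-T)|k|}U^*(T)$ for $t>T$. We claim that

$$
\|U^*\|_X+\big\|t|k|wU^*\big\|\le C\varepsilon_0 .
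$$

Since $E\le e^{t|k|/2}$, we have $|qEU^*(t)|_2\le C\varepsilon_0$ for all $t$. On $(0,T)$, the $L^2$ norms in time are controlled by

$$
|k|^{1/2}(1+t|k|)Ee^{-T|k|}\le CT^{-1/2},
$$

and $\partial_tU^*$ is controlled by (3.1) and Step 2 of Proposition 3.4. On $(T,\infty)$, the bounds follow from the explicit formula by integrating first in $t$.

Let $g=1_{\Gamma\cap\{|k|>R\}}|k|q\hat\Phi$. Then $|g|_2\to0$ as $R\to\infty$. For large $R$, Proposition 5.1 gives a solution $U^*+W$ on $I$ with $\|W\|_X\le\varepsilon$. This is the required estimate.

By the trace condition, $\Pi(f(0)-f^*(0)-\Phi)$ has bounded spectrum, so it lies in $\mathcal H^{r,r}$. The complementary projection lies in $\mathcal H^{r,r}$ by (1.6), and so does $f^*(0)$ by hypothesis. Hence $f(0)-\Phi\in\mathcal H^{r,r}$. Reversing time again completes the proof. ∎

### 5.4. Proof of Corollary 2.5

*(a)* Take $s=\frac12+\alpha$, choose $r>N$ so large that (1.4) holds, and put $\gamma=s/r<1$. Let $\phi$ be a real-valued Schwartz function with $\phi(0)=1$ and spectrum in $\{1\le|k_1|\le3/2,\ |k_2|\le1\}$. Let $(x^j)$ be a sequence in $\Sigma$ all of whose tails are dense in $\Sigma$. We define

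$$
\Phi=\sum_{j\ge1}\Phi_j,\qquad\Phi_j(x)=2^{-j(1+\alpha)}\phi\big(2^j(x_1-x_1^j),\,2^{\gamma j}(x_2-x^j_2)\big),
$$

and we periodize $\Phi_j$ when $\mathbb D=\mathbb T^2$.

On the spectrum of $\Phi_j$ we have $|k|q\le C2^{j(1+s)}$. Thus

$$
\|\Phi_j\|_{s,r}^2\le C2^{j(2s-2\alpha-1-\gamma)}=C2^{-\gamma j},
$$

and $\Phi\in\mathcal H^{s,r}$. Each $\Phi_j$ has frequency comparable to $2^j$ and size at most $C2^{-j(1+\alpha)}$, so $\Phi\in C^{1,\alpha}$. The rapid decay of $\phi$ shows that $\Phi$ is smooth outside $\Sigma$.

Suppose that $\Phi$ were $C^{1,\alpha'}$ near a point $x^0\in\Sigma$, with $\alpha<\alpha'\le1$. We can extract $\Phi_j$ from $\Phi$ by convolution in $x_1$ with $2^j\varphi(2^j\,\cdot)$, where $\varphi$ is a fixed Schwartz function whose moments all vanish. Taylor's formula then gives $|\Phi_j|\le C2^{-j(1+\alpha')}$ near $x^0$. This contradicts $\Phi_j(x^j)=2^{-j(1+\alpha)}(1+o(1))$.

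Since $f(T)-\Phi\in\mathcal H^{r,r}\subset C^N$, assertion (a) follows.

*(b)* Take $s=6/5$ and $r=2s=12/5$, and let $\Phi$ be the stated profile. By the binomial series, up to a constant,

$$
\Phi=\operatorname{Re}\sum_{n\ge1}c_ne^{inx_1}\sum_{|j|\le n}4^{-n}\binom{2n}{n+j}e^{ijx_2},\qquad|c_n|\le C|c_*|n^{-5/2}.
$$

Using $4^{-n}\binom{2n}{n+j}\le Cn^{-1/2}e^{-j^2/(2n)}$, we obtain

$$
\|\Phi\|_{s,r}^2\le C|c_*|^2\sum_nn^{-4}\sum_j\big(n^{2s}+|j|^{4s}\big)e^{-j^2/n}\le C|c_*|^2\sum_nn^{2s-7/2}<\infty .
$$

Since $r>2$, we have $f(T)-\Phi\in C^2$. On the line $x_2=0$,

$$
\Phi=|x_1|^{3/2}\operatorname{Re}\big(c_*e^{\mp3\pi i/4}\big)+O(|x_1|^{5/2})\qquad\text{as }x_1\to0^\pm .
$$

The two coefficients cannot both vanish, so $f(T)$ is not $C^{1,1}$ near the origin.

Finally, in both cases $f(t)\to f(T)$ in $C^1$. If $\|\nabla^2f(t_n)\|_{L^\infty(B)}$ were bounded along some sequence $t_n\uparrow T$, then $f(T)$ would belong to $C^{1,1}(B)$. We have just shown that this is false. ∎
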